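\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sss}{S^2\times S^2}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ti}{\tilde\iota}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Exotic symmetries that survive stabilization]{Exotic symmetries of knotted spheres and small closed $4$-manifolds that survive stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

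\begin{document}

\begin{abstract}
We construct infinitely many closed $4$-manifolds with $b_2=0$, all homeomorphic to $S^1\times L(4,1)$, each having an exotic diffeomorphism that remains exotic after connected sum with one $\sss$. We also construct a link of two spheres in the standard $\sss$ with a symmetry that is smoothly trivial on the ambient manifold and topologically trivial relative to the link, but is not smoothly trivial relative to the link even after one stabilization. The examples come from a twist spun knot. They are detected by a mod $2$ count of real monopoles in a one-parameter family.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism of a $4$-manifold is \emph{exotic} if it is isotopic to the identity topologically but not smoothly. In simply-connected $4$-manifolds, exotic behavior disappears after enough \emph{stabilizations}, that is, connected sums with $\sss$. This holds for the manifolds themselves~\cite{wall}, for their diffeomorphisms~\cite{quinn,gghkp}, and for surfaces in them~\cite{galvin}. The basic problem is how many stabilizations are needed.

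For closed surfaces in closed manifolds, the known results say that one is enough. Kim~\cite{kim} studied rim surgery, twist rim surgery and annulus rim surgery, and showed that they are undone by one copy of the twisted sphere bundle under hypotheses that preserve the knot group. Auckly, Kim, Melvin, Ruberman and Schwartz~\cite{akmrs} proved an isotopy theorem for all surfaces with simply-connected complement, and Malech~\cite{malech} obtained isotopies for further constructions.

Most known failures of this principle need a boundary~\cite{lin-mukherjee,hkm,kpt-two}. The closed exception is due to Lin~\cite{lin}: the Dehn twist along the neck of $K3\cs K3$, shown to be exotic by Kronheimer and Mrowka~\cite{km}, survives one stabilization. His proof rests on the Bauer--Furuta invariant of $K3$, and the manifold has $b_2=44$. At the other extreme, Kang, Park and Taniguchi~\cite{kpt} recently found an exotic diffeomorphism of $S^4$ and asked how many stabilizations it survives. Their invariant cannot show that it survives one, since a stabilization makes the relevant moduli space have negative dimension.

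\begin{question}\label{Q}
Can exotic behavior survive a stabilization in a closed $4$-manifold with no second homology? Can it survive when it is carried by a closed knotted surface in a standard closed manifold?
\end{question}

We answer both parts affirmatively for diffeomorphisms. Theorem~\ref{T:A} gives, to our knowledge, the first closed examples with $b_2=0$, or even with signature zero. Theorem~\ref{T:B} gives a symmetry of two knotted spheres in $\sss$.

Miyazawa's degree~\cite{miyazawa} counts real monopoles, which come in free $\Z_4$-orbits. These orbits disappear after one stabilization. However, if we rotate the part of the manifold that carries an orbit, the orbit sweeps out a circle with odd holonomy. The obstruction bundle contributed by $\sss$ is a M\"obius band over this circle, so one solution is forced to remain. We arrange for the rotation to be topologically trivial by making the rotated part an exotic copy of $I\times L(4,1)$.

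That Miyazawa's degree modulo $8$ controls an invariant of a mapping torus was discovered in~\cite{kpt}, for the ordinary monopole equations and a covering involution. Konno~\cite{konno} uses Dehn twists that are trivial on a standard piece and nontrivial on a homeomorphic one. Our topological argument is modeled on that of Kim and Ruberman~\cite{kim-ruberman} for cyclic knot surgery.

\begin{remark}
Our results concern symmetries of surfaces. We do not produce two topologically isotopic closed surfaces in a closed $4$-manifold that fail to be smoothly isotopic after one stabilization, and that question is left open. Our invariant also says nothing about two stabilizations, or about the twisted bundle.
\end{remark}

\section{Main Theorems}

In a manifold that is not simply connected, stabilizing a diffeomorphism involves a choice. Our results hold for every choice.

\begin{definition}
Let $f$ be an orientation-preserving diffeomorphism of a connected $4$-manifold $X$. A \emph{single stabilization} of $f$ is a diffeomorphism $f'\cs\id$ of $X\cs\sss$, where $f'$ is smoothly isotopic to $f$ and is the identity on the ball used for the sum. Suppose $f$ is the identity near a surface $\Sigma$. We work \emph{relative to $\Sigma$} by taking the ball off $\Sigma$ and requiring all isotopies to fix a neighborhood of $\Sigma$.
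\end{definition}

\begin{thm}\label{T:A}
There are infinitely many pairwise non-diffeomorphic smooth manifolds $X$ homeomorphic to $S^1\times L(4,1)$, each having a diffeomorphism $\delta$ such that:
\begin{enumerate}
\item $\delta$ is topologically isotopic to the identity;
\item $\delta$ becomes smoothly isotopic to the identity after sufficiently many stabilizations;
\item no single stabilization of $\delta$ is smoothly isotopic to the identity.
\end{enumerate}
\end{thm}

The topological isotopy in (1) fixes an open set, so stabilizing there gives an exotic diffeomorphism of $X\cs\sss$. Part (2) is not automatic, since a Kirby--Siebenmann class enters when $X$ is not simply connected~\cite{oprw}.

For the second theorem, call a pair of disjoint spheres in $\sss$ \emph{standard} if it consists of the sections of square $4$ and $-4$ of the Hirzebruch surface $\mathbb F_4\cong\sss$.

\begin{thm}\label{T:B}
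There are a smooth link $\Sigma$ of two spheres in the standard $\sss$, topologically isotopic to the standard pair, and a diffeomorphism $f$ of $\sss$ that is the identity near $\Sigma$, such that:
\begin{enumerate}
\item $f$ is smoothly isotopic to the identity of $\sss$;
\item relative to $\Sigma$, the map $f$ is topologically isotopic to the identity, and it becomes smoothly so after sufficiently many stabilizations;
\item relative to $\Sigma$, no single stabilization of $f$ is smoothly isotopic to the identity.
\end{enumerate}
\end{thm}

\begin{remark}
One can place a small unknot in $K3\cs K3$ and regard Lin's twist as a symmetry of it, but then the surface plays no role. Part (1) of Theorem~\ref{T:B} says that here the exotic behavior belongs entirely to the surface.
\end{remark}

We construct the examples in Section~\ref{S:construction} and the invariant in Section~\ref{S:basic}. The theorems are proved in Sections~\ref{S:A} and~\ref{S:B}.

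\section{Surgery constructions from a twist spun knot}\label{S:construction}

\subsection{A normal generator}
Let $K$ be the pretzel knot $P(-2,3,7)$. Let $M$ be the result of surgery on the $2$-twist spin of $K$ in $S^4$, and let $\gamma_0\subset M$ be the meridian. By Zeeman~\cite{zeeman}, $M$ is the mapping torus of the covering involution on the double branched cover of $K$, which is the Brieskorn homology sphere $\Sigma(2,3,7)$. Thus $G=\pi_1(M)=\Gamma\rtimes\Z$ with $\Gamma$ perfect, and $\gamma_0^2$ is central.

Since $K$ is a Montesinos knot, the involution preserves the Seifert fibration. It covers a reflection of the base orbifold that fixes the three cone points. This gives a surjection from $G$ onto the reflection group
\[
\Delta=\langle a,b,c\mid a^2,\ b^2,\ c^2,\ (ac)^2,\ (ab)^3,\ (bc)^7\rangle .
\]
It carries $\Gamma$ onto the rotation subgroup. Its kernel $A$ is the abelian group generated by $\gamma_0^2$ and the regular fiber.

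Changing the normal generator of a $2$-knot group is a device due to Plotnick~\cite{plotnick}. We use it to make a quotient collapse.

\begin{lemma}\label{L:gamma}
There is an element $\gamma\in G$ that generates $H_1(M)\cong\Z$ and satisfies $G/\nc{\gamma^4}\cong\Z_4$. In particular, $\gamma$ normally generates $G$.
\end{lemma}

\begin{proof}
A preimage of $abc$ has odd homology class. Multiplying it by a power of $\gamma_0^2$, we obtain a preimage $\gamma$ that generates $H_1(M)$.

The rotation subgroup of $\Delta$ is generated by $x=ac$ and $y=ab$, of orders $2$ and $3$, and $(abc)^2=(yxy^{-1})x$. So in $\Delta/\nc{(abc)^4}$ the involutions $x$ and $yxy^{-1}$ commute. Conjugating by $y$, the three elements $y^ixy^{-i}$ commute pairwise. They generate an abelian normal subgroup of the image of the rotation subgroup, with cyclic quotient. That image is therefore solvable.

Since $A$ is abelian, the image of $\Gamma$ in $G/\nc{\gamma^4}$ is solvable too. It is also perfect, so it is trivial.
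\end{proof}

Represent $\gamma$ by an embedded circle and put $N=M-\operatorname{int}\nu(\gamma)$. Then $\p N=S^1\times S^2$ and $\pi_1(N)=G$. The infinite cyclic cover of $N$ is the complement of a neighborhood of a line in $\R\times\Sigma(2,3,7)$, and it is acyclic. To \emph{insert $N$ along a loop $\ell$} in an oriented $4$-manifold is to replace $\nu(\ell)=S^1\times B^3$ by $N$, matching orientations and the two circle directions. Either framing may be used.

\subsection{Inserting $N$ in a product}
Write $L=L(4,1)$. The Hopf action makes $L$ a principal circle bundle over $S^2$, and each orbit generates $\pi_1(L)=\Z_4$. Let $P=[-1,1]\times L$, and let $P_N$ be the result of inserting $N$ along an orbit $\ell\subset\{0\}\times L$.

\begin{lemma}\label{L:homeo}
There is a homeomorphism $\psi\colon P_N\to P$ that is the identity near the boundary and has vanishing Casson--Sullivan invariant.
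\end{lemma}

\begin{proof}
By van Kampen's theorem and Lemma~\ref{L:gamma}, $\pi_1(P_N)=G/\nc{\gamma^4}=\Z_4$. The identity of $\p N$ extends to a map $N\to S^1\times B^3$, which is a homology equivalence with $\Z[\Z]$ coefficients. Extend it by the identity to a map $P_N\to P$. This induces isomorphisms on $\pi_1$ and on homology with $\Z[\Z_4]$ coefficients, so it is a homotopy equivalence. It is simple because $\operatorname{Wh}(\Z_4)=0$.

Its normal invariant comes from $[(S^1\times B^3,\p),G/\mathrm{TOP}]\cong\Z$. This group is detected by the signature, so the normal invariant is zero. Also $L_5^s(\Z[\Z_4])=0$ by~\cite{wall-L}. The topological surgery sequence is exact for finite groups~\cite[Chapter 11]{fq}, so the map is homotopic rel boundary to a homeomorphism.

For a compact orientable smooth $4$-manifold with finite cyclic fundamental group, every class in $H^3(\,\cdot\,,\p;\Z_2)$ is the Casson--Sullivan invariant of a self-homeomorphism rel boundary~\cite[Theorem 1.7]{galvin}. Here the group is $\Z_2$ and the invariant is additive. So we may compose with a self-homeomorphism of $P$ to make it vanish.
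\end{proof}

\subsection{The manifolds and the twist}\label{S:twist}
Let $X_0=S^1\times L$, a circle bundle over $S^1\times S^2$ by the Hopf action. Fix $n\ge1$ and choose points $(x_i,p_i)\in S^1\times S^2$ for $0\le i<2n$, with the $x_i$ distinct and the $p_i$ distinct. Let $\ell_i$ be the orbit over $(x_i,p_i)$, and let $\nu(\ell_i)$ be the preimage of a small ball. Define $X=X_n$ by inserting a copy $N_i$ of $N$ along each $\ell_i$. Applying Lemma~\ref{L:homeo} in $2n$ disjoint slabs shows that $X$ is homeomorphic to $X_0$.

The circle acts on the complement of the $N_i$. Let $h$ be an invariant smooth real function on this complement that is a constant integer near each $\p N_i$. Then
\[
\delta_h(y)=e^{2\pi i h(y)}\cdot y
\]
extends by the identity to a diffeomorphism of $X$. By linear interpolation, its isotopy class depends only on those integers. We put $\delta=\delta_h$, where $h=1$ near $\p N_0$ and $h=0$ outside a collar of $\p N_0$. Thus $\delta$ rotates the neck around $N_0$ once in the $S^1$ direction.

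\begin{proposition}\label{P:top}
The map $\delta$ is isotopic to the identity by a topological isotopy supported in the slab $P_N$ containing $N_0$. This isotopy has vanishing Kirby--Siebenmann invariant.
\end{proposition}

\begin{proof}
Choose a function $h'$ of the $[-1,1]$ coordinate that vanishes near $\pm1$ and equals $1$ outside collars on which $\psi$ is the identity. Then $\delta$ is smoothly isotopic to $\delta_{h'}$ within $P_N$, and $\delta_{h'}$ is supported in those collars. Hence $\psi\delta_{h'}\psi^{-1}$ is the diffeomorphism of $P$ given by the same formula. On $P$ the circle acts everywhere, so $\Phi_u=\delta_{uh'}$, $0\le u\le1$, is a smooth isotopy rel boundary from the identity to this map. The required isotopy is $\psi^{-1}\Phi_u\psi$.

Its Kirby--Siebenmann invariant is the obstruction to a homotopy, rel $\p(P_N\times I)$, between two lifts of the stable tangent microbundle to $BO$. These are the given lift and its pullback by the isotopy. Since the Casson--Sullivan invariant of $\psi$ vanishes, there is a homotopy $H$ between the lift on $P_N$ and the pullback of the lift on $P$, constant on the collars. Apply $H$ once for $\psi$ and once for $\psi^{-1}$, and use that $\Phi$ is smooth. This joins the two lifts over $P_N\times I$. At $u=0$ and $u=1$ the map $\Phi_u$ is supported in the collars, so there the resulting homotopy is $H$ followed by its reverse. The obstruction therefore vanishes.
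\end{proof}

A topological isotopy rel boundary between diffeomorphisms, with vanishing Kirby--Siebenmann invariant, can be replaced by a smooth isotopy after enough stabilizations~\cite[Corollary C]{oprw}. So Proposition~\ref{P:top} proves parts (1) and (2) of Theorem~\ref{T:A}.

\section{Basic Construction}\label{S:basic}

\subsection{Real monopoles}
We recall the setting of~\cite{nakamura,kato,miyazawa}. A \emph{real spin structure} on an oriented $4$-manifold $X$ consists of a connected double cover $\widetilde X$ with deck transformation $\iota$, a spin structure on $\widetilde X$, and a lift $\ti$ of $\iota$ with $\ti^{\,2}=-1$. Its automorphisms over the identity of $X$ are the powers of $\ti$. Let $\xi$ be the flat real line bundle of the cover. All closed manifolds in this section will satisfy
\[
\sigma(X)=0,\qquad H^1(X;\xi)=0,\qquad b:=b^+(X;\xi)\in\{0,1\}.
\]

The quaternionic structure $j$ on spinors commutes with $\ti$. A spinor on $\widetilde X$ is \emph{real} if it is fixed by $j\ti$. An imaginary-valued form $a$ is \emph{real} if $\iota^*a=-a$. On real configurations of class $L^2_3$ we have the monopole map
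\begin{equation}\label{E:F}
F(a,\phi)=\bigl(d^*a,\ d^+a-q(\phi),\ D\phi+a\cdot\phi\bigr),
\end{equation}
whose zero set is compact. It is equivariant for $\Z_4=\langle j\rangle$. Here $j$ acts by $-1$ on forms and as a complex structure on real spinors, and $\ti$ acts as $j^{-1}$ on both.

The operator $d^*+d^+$ is injective, with cokernel of dimension $b$. Projection to an eigenspace of $\ti$ identifies the real spinors, with complex structure $j$, with the spinors of a $\mathrm{Spin}^c$ structure on $X$ whose determinant line is flat. So $D$ has complex index $-\sigma(X)/8=0$.

When $b=0$, the map $F$ has a degree $\deg X$, defined up to sign. It is $\pm1$ if $X$ has positive scalar curvature. The manifold $M$ has a unique connected double cover, and a real spin structure that is unique up to the sign of $\ti$. This sign does not affect the degree.

\begin{theorem}[\cite{miyazawa}, {\cite[Proposition 7.3]{mpt}}]\label{T:three}
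$|\deg M|=3$.
\end{theorem}

More precisely, Miyazawa proves that the degree of the $k$-twist $\alpha$-roll spin of a knot equals the degree of the knot, up to sign, when $k+2\alpha\equiv2\pmod4$. He computes the degree of $P(-2,3,7)$ to be $\pm3$. We take $(k,\alpha)=(2,0)$. The surgery formula of~\cite{mpt} identifies the degree of a $2$-knot with that of the real spin manifold obtained by surgery on it.

\subsection{Counting orbits}
By a \emph{family of type $b$} over a compact manifold we mean a smooth $\Z_4$-equivariant map of Hilbert bundles
\[
F=l+c\colon\ \mathcal U\oplus\mathcal V\longrightarrow\mathcal U'\oplus\mathcal V',
\]
together with a bounded invariant neighborhood $\Omega$ of the zero section that has no zeros on its boundary. We require the following.
\begin{itemize}
\item $j$ acts by $-1$ on $\mathcal U,\mathcal U'$ and as a complex structure on $\mathcal V,\mathcal V'$.
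\item $l=l_{\mathcal U}\oplus l_{\mathcal V}$ is linear and Fredholm, $l_{\mathcal U}$ is injective with cokernel of rank $b$, and $l_{\mathcal V}$ has index zero.
\item $c$ is compact, vanishes on $\mathcal U$, and has zero derivative along the zero section.
\end{itemize}
Only zeros in $\Omega$ are counted. The group $\Z_4$ acts freely on all zeros off the zero section. A homotopy is a family over the product of the base with an interval.

Suppose the base is a point or a circle. Choose a complex-linear finite rank operator $\Pi$ such that $l_{\mathcal V}+\Pi$ is invertible. It determines a trivialization $t=\det(l_{\mathcal V}+\Pi)$ of the determinant line of $l_{\mathcal V}$. We \emph{regularize} $F$ by an equivariant compact change, supported in $\Omega$ and zero on $\mathcal U$, so that $F=l+\Pi$ near the zero section and all other zeros are transverse.

For type $0$ over a point, let $m(F)\in\Z_2$ be the number of free orbits of zeros. The four points of an orbit have the same sign, so the degree is $\pm(1+4r)$ with $r\equiv m(F)\pmod2$. Hence
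\begin{equation}\label{E:m}
m(F)=1\quad\Longleftrightarrow\quad \deg F\equiv\pm3\pmod 8 .
\end{equation}
For type $1$ over a circle the free zeros are again finite in number. Let $\varepsilon(F,t)\in\Z_2$ be the number of orbits.

\begin{lemma}\label{L:surface}
Let $F$ be a family of type $1$ over a compact oriented surface $S$, regularized over $\p S$ with trivialization $t$. The number of free orbits of zeros over $\p S$ is congruent mod $2$ to the relative Chern number $c_1(\det l_{\mathcal V},t)$.
\end{lemma}

\begin{proof}
Extend $\Pi$ generically over $S$. Then $l_{\mathcal V}+\Pi$ fails to be invertible at finitely many points, where its determinant vanishes transversely. Their number is congruent to the relative Chern number.

Near such a point, choose a complex coordinate $z$ on $S$ and trivializations in which $l_{\mathcal V}+\Pi$ is $(\phi_0,\phi_1)\mapsto(z\phi_0,\phi_1)$, with $\phi_0\in\C$. Let $e$ span a complement to the image of $l_{\mathcal U}$, and let $\beta(z)$ be a bump function. Extend the regularization over $S$ so that near the zero section it equals
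\[
l+\Pi+\beta(z)\operatorname{Re}(\phi_0^2)\,e
\]
over these neighborhoods, and $l+\Pi$ elsewhere. The added term is equivariant because $(i\phi_0)^2=-\phi_0^2$.

The free zeros near the zero section are given by $z=0$, $\phi_1=0$, $\operatorname{Re}(\phi_0^2)=0$, with zero $\mathcal U$ component. These are four rays, forming a single orbit. Make the remaining zeros transverse. The free zeros modulo $\Z_4$ then form a $1$-manifold. Its boundary consists of the orbits over $\p S$, and it has one open end for each special point.
\end{proof}

Taking $S$ to be an annulus shows that $\varepsilon(F,t)$ is well defined and homotopy invariant. It also shows that $\varepsilon$ changes by $1$ when $t$ changes by one full turn.

\subsection{The invariant of a mapping torus}
Let $E\to S^1$ be a bundle of closed real spin manifolds, and let $F_E$ be its family of monopole maps. After choosing fiberwise metrics and a horizontal distribution, the line $\det D$ carries the Bismut--Freed connection~\cite{bf}.

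Over any base, the curvature of this connection is a multiple of the fiber integral of the degree $6$ part of $\widehat A\,e^{c_1/2}$. Here $c_1=0$ as a form, and $\widehat A$ has no part of degree $6$. So the connection is always flat. It follows that the winding of a trivialization relative to the connection,
\[
w(t)=\frac1{2\pi}\oint\operatorname{Im}\frac{\nabla t}{t}\in\R,
\]
is independent of the metrics and the distribution. If $E$ extends over a disk, then $w(t)=\pm c_1(\det D,t)$.

For a product of such families we add the winding functions. For a family or a product of total type $1$, define
\[
\theta=\varepsilon(F,t)-w(t)\ \in\ \R/2\Z .
\]
This does not depend on $t$. Applying Lemma~\ref{L:surface} to a disk gives the following.

\begin{proposition}\label{P:trivial}
If $E$ is a product bundle of real spin manifolds with $b=1$, then $\theta(E)=0$. \qed
\end{proposition}

Write $W[k]$ for the mapping torus of $\ti^{\,k}$ on a real spin manifold $W$. As a bundle of manifolds it is $S^1\times W$.

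\begin{lemma}\label{L:constant}
Let $W_0,W_1$ have $b=0$, let $W_2$ have $b=1$, and let $k_2$ be even. Then
\[
\theta\bigl(F_{W_0[k_0]}\times F_{W_1[k_1]}\times F_{W_2[k_2]}\bigr)=k_0\,m(F_{W_0})+k_1\,m(F_{W_1})\pmod 2 .
\]
\end{lemma}

\begin{proof}
Regularize each $F_{W_i}$ over a point. By equivariance these choices descend to the mapping tori. The resulting trivialization is parallel, so $w(t)=0$.

Since $F_{W_2}$ has index $-1$, its only zero is the origin. Let $Z_0,Z_1$ be the finite zero sets of the other two maps, containing $r_0,r_1$ free orbits. The free zeros of the product form the mapping torus of $(j^{-k_0},j^{-k_1})$ on $(Z_0\times Z_1)-\{0\}$. They are cut out cleanly, and the cokernel is the line coming from $W_2$. On this line $j$ acts by $-1$, and the monodromy acts trivially since $k_2$ is even.

So $\varepsilon$ is the value of $w_1$ of the cokernel bundle on the quotient circles. An orbit of points $(z_0,z_1)$ contributes $k_0$ if $z_0\ne0$, as one sees by using $z_0$ to orient the line. It contributes $k_1$ if $z_0=0$. The total is $k_0(r_0+4r_0r_1)+k_1r_1$.
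\end{proof}

\subsection{Gluing along $S^1\times S^2$}
Let $C=S^1\times B^3$ and $Y=\p C$, with their connected double covers. Then $H^*(C;\xi)=H^*(Y;\xi)=0$. A real spin structure on a collar of $Y$ with this cover extends over $C$.

Suppose that $E\to S^1$ is cut by a neck $Y[k]$ into two bundles $E_B$ and $E_V$, whose fibers $B$ and $V$ have signature zero. Cap them with $C[k]$ to obtain closed bundles $\widehat E_B$ and $\widehat E_V$.

\begin{proposition}\label{P:gluing}
Up to products with linear isomorphisms, $F_E$ is homotopic to $F_{\widehat E_B}\times F_{\widehat E_V}$, by a homotopy that matches the winding functions. The same holds over a point, so the degree is multiplicative.
\end{proposition}

\begin{proof}
We adapt Bauer's permutation argument~\cite{bauer}. Give $Y$ a product metric and $C$ a metric of positive scalar curvature with a cylindrical collar. Consider the three families with fibers
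\[
B\cup V,\qquad C\cup C,\qquad C\cup C,
\]
each with a neck $[-T,T]\times Y$. We call the compact pieces outside the necks the \emph{bodies}. Permuting the right halves cyclically gives $B\cup C$, $C\cup C$ and $C\cup V$.

By positive scalar curvature, the map for $C\cup C$ has only the zero solution and has invertible linearization. So it is homotopic to a linear isomorphism, with parallel determinant section. It is therefore enough to compare the two triples. Constants below are independent of $T$ and of the point of the base.

\smallskip
\emph{Step 1: a linear estimate.} On each of these manifolds, for large $T$,
\begin{equation}\label{E:linear}
\|a\|_\infty\le C_1\|(d^*+d^+)a\|_\infty .
\end{equation}
If not, take a sequence of counterexamples of norm one and pass to a limit near their maxima. This gives a nonzero bounded solution of $(d^*+d^+)a=0$, either on $\R\times Y$ or on a body with an infinite cylindrical end. The tangential operator is invertible because $H^*(Y;\xi)=0$. So there is no such solution on $\R\times Y$, and on a body any such solution decays exponentially. It is then an $L^2$ harmonic form, and it vanishes because the body has $H^1(\,\cdot\,;\xi)=0$.

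\smallskip
\emph{Step 2: the homotopy.} Let $r$ be the neck coordinate. Choose a cutoff $\rho$ that equals $0$ for $|r|\le T/3$ and equals $1$ for $|r|\ge 2T/3$ and on the bodies, with $|d\rho|=O(1/T)$. Write the product of the three maps as $l+c$. Deform it through the maps $l+\kappa c$, where $\kappa=1-u+u\rho$ and $0\le u\le1$. Do the same for the second triple.

Next choose a path in $SO(3)$ from the identity to the cyclic permutation, parametrized by $r\in[-T/3,T/3]$. Acting on triples of sections, it identifies the configuration spaces of the two triples. This identification is $\Z_4$-equivariant and compatible with the monodromy. It carries $l+\rho c$ for the second triple to $l+\Lambda+\rho c$ on the first. Here $\Lambda$ is an operator of order zero, supported in $|r|\le T/3$, and it is $O(1/T)$ together with its derivatives. The maps $l+u\Lambda+\rho c$ complete the homotopy.

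\smallskip
\emph{Step 3: bounds.} We claim that for large $R$, and $T\ge T_0(R)$, every zero of these maps with $\|a\|_\infty\le4R$ has $\|a\|_\infty\le R$.

Let $\kappa$ denote the cutoff in use. It vanishes on the support of $\Lambda$ whenever $\Lambda$ is present. Where $\kappa\neq0$ we have
\[
d^+(\kappa a)=\kappa^2q(\phi)+(d\kappa\wedge a)^+ .
\]
So the Weitzenb\"ock formula for the connection $\kappa a$ gives, for some $c_0>0$,
\[
\tfrac12 d^*d|\phi|^2+|\nabla\phi|^2+\tfrac s4|\phi|^2+c_0\kappa^2|\phi|^4\le O(R/T)\,|\phi|^2+O(1/T)\,|\phi||\nabla\phi| .
\]
The right side is absent on the bodies. For $|r|\le T/3$ we read this as an inequality for the triple of spinors. Elsewhere it holds for each spinor separately.

The scalar curvature $s$ is a positive constant on the necks. For large $T$ it follows that $d^*d|\phi|^2\le-\frac s4|\phi|^2$ there. Hence the triple is exponentially small on $|r|\le T/3$, compared with its supremum, and no single spinor has a positive local maximum on the rest of the necks. So the largest value of $|\phi|$ occurs on a body, where $\kappa=1$. There the inequality gives $|\phi|\le C_0$, with $C_0$ independent of $R$. Now~\eqref{E:linear} gives
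\[
\|a\|_\infty\le C_2+O(1/T)\|a\|_\infty ,
\]
with $C_2$ independent of $R$. This proves the claim.

By elliptic regularity, the zeros with $\|a\|_\infty\le R$ form a compact set, and by the claim it is open in the set of all zeros. Take $\Omega$ to be a small neighborhood of it. The identification in Step 2 changes the supremum norm by a factor of at most $\sqrt3$, so it respects this choice. For the original monopole maps the same estimate holds with no hypothesis on $a$, so $\Omega$ contains all of their zeros.

\smallskip
\emph{Step 4: winding.} This is the surgery property of determinant lines with invertible boundary operator; compare~\cite{piazza}. The Dirac operator on $Y$ is invertible. On $B$ or $V$ with a cylindrical end, $D$ has the same index as on the capped manifold, namely zero. Complex bundles over $S^1$ are trivial. So we can make these two families invertible by adding finite rank operators $\Pi$ with smooth compactly supported kernels. Enlarge the bodies to contain the supports, and take $\Pi=0$ on $C$.

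For large $T$, the operators $Q=D+\Pi$ on all the closed manifolds have uniformly bounded inverses. So $Q+u\Lambda$ is invertible as well, and the trivializations $t=\det Q$ correspond under our homotopy.

Use the product horizontal distribution on the necks and caps. Then $\operatorname{Im}(\nabla t/t)$ is the imaginary part of the heat-regularized trace of $Q^{-1}\nabla Q$, and $\nabla Q$ is supported in $B$ and $V$. Near $B$, the inverses of $Q$ on $B\cup V$ and on $B\cup C$ differ by a smoothing operator that is exponentially small in $T$. The two heat kernels agree there to all orders at time zero. So the contributions of $B$ to the two regularized traces differ by $o(1)$ as $T\to\infty$, and likewise for $V$.

Thus the total windings for the two triples differ by $o(1)$. Both are independent of $T$, so they are equal.
\end{proof}

\section{Stabilization of the twist; Proof of Theorem~\ref{T:A}}\label{S:A}

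Let $X=X_n$ and $\delta$ be as in Section~\ref{S:twist}. We first give $X$ a real spin structure. The projection $\pi_1(X)=\Z\times\Z_4\to\Z_4$ defines a double cover $\widetilde X$, and a real line bundle over $\widetilde X$ to which $\iota$ lifts with square $-1$. Twist the pullback of a spin structure on $X$ by this line bundle.

The bundle $\xi$ is nontrivial on each Hopf orbit. We have $H^*(X_0;\xi)=0$, and $H^*(M;\xi)=0$ because $M$ and its double cover both have the rational homology of $S^1\times S^3$. By the Mayer--Vietoris sequence, $X$ and its pieces are acyclic with coefficients in $\xi$. Hence $X\cs\sss$ has $H^1(\,\cdot\,;\xi)=0$ and $b=1$.

\begin{proof}[Proof of Theorem~\ref{T:A}]
Since $X_0$ has positive scalar curvature, Proposition~\ref{P:gluing} and Theorem~\ref{T:three} give $|\deg X_n|=3^{2n}$. Each $X_n$ has only finitely many real spin structures, so the $X_n$ represent infinitely many diffeomorphism types. Parts (1) and (2) were proved in Section~\ref{S:twist}. It remains to prove (3).

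We first describe all single stabilizations of $\delta$. Choose a small disk in $S^2$ that misses the projections of the tubes $\nu(\ell_i)$ and of the support of $\delta$. Its preimage in $X$ is $T^2\times D^2$, and $\pi_1(T^2)\to\pi_1(X)$ is onto. Let $\ell$ be a Hopf orbit in this region, and form the sum with $\sss$ inside $\nu(\ell)\cong C$.

Two stabilizations differ, up to isotopy, by dragging the summand around a loop of frames in $X$. A loop that only rotates the frame gives the boundary twist of the punctured $\sss$, which a circle action trivializes. Every loop in $X$ is realized by moving $\nu(\ell)$ with the $T^2$-action. So the mapping torus $E$ of any single stabilization is obtained from the mapping torus $E_\delta$ of $\delta$ by removing a moving copy of $C$ and gluing in the constant family $C\cs\sss$.

Suppose the stabilization is smoothly isotopic to the identity. Then $E$ is a trivial bundle. Give it the product real spin structure. By Proposition~\ref{P:trivial}, $\theta(E)=0$.

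We now compute $\theta(E)$ by cutting. On the constant piece $C\cs\sss$ the real spin structure has some monodromy $\ti^{\,k_2}$. This piece carries all of $H^+(\,\cdot\,;\xi)$, on which $\ti$ acts by $-1$. The bundle $H^+$ is trivial for $E$, so $k_2$ is even. Put $W_2=(S^1\times S^3)\cs\sss$. By Proposition~\ref{P:gluing}, we may replace $F_E$ by $F_{E_\delta}\times F_{W_2[k_2]}$.

Next cut $E_\delta$ along the outer boundary of the collar that supports $\delta$. The outer piece is constant, with some monodromy $\ti^{\,k_1}$. Capping it gives $W_1[k_1]$, where $W_1$ is $X_0$ with $2n-1$ copies of $N$ inserted.

Capping the inner piece gives a bundle with fiber $N_0\cup C=M$ and monodromy $\delta$. Rotating the cap is an isotopy from $\delta$ to the identity that fixes $N_0$. So this bundle is $M[k_0]$ for some $k_0$. The twist $\delta$ turns the collar once along a loop on which $\xi$ is nontrivial. Its lift that equals $\iota^{k_1}$ outside the collar therefore equals $\iota^{k_1+1}$ over $N_0$. Hence $k_0+k_1$ is odd.

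We have $|\deg M|=3$ and $|\deg W_1|=3^{2n-1}\equiv3\pmod 8$. By~\eqref{E:m}, $m(F_M)=m(F_{W_1})=1$. Proposition~\ref{P:gluing} and Lemma~\ref{L:constant} now give
\[
\theta(E)=\theta\bigl(F_{M[k_0]}\times F_{W_1[k_1]}\times F_{W_2[k_2]}\bigr)=k_0+k_1=1\pmod 2 .
\]
This contradicts $\theta(E)=0$.
\end{proof}

\section{Stabilization for knotted spheres; Proof of Theorem~\ref{T:B}}\label{S:B}

Let $W$ be the result of surgery on $\gamma\subset M$, with either framing. By Lemma~\ref{L:gamma} it is a homotopy $4$-sphere. We do not need to know whether it is standard.

\begin{lemma}\label{L:W}
$W\cs\sss$ is diffeomorphic to $\sss$.
\end{lemma}

\begin{proof}
The two spin structures on $M$ differ on $\gamma$, so one of them extends over the given surgery. Frame the meridian $\gamma_0$ so that the same spin structure extends over surgery on $\gamma_0$. That surgery yields either $S^4$ or the Gluck twist on a twist spun knot, which is also $S^4$ by Gordon~\cite{gordon}.

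Surgery on both circles gives a spin manifold. It is obtained by surgery on one circle from each of the simply-connected manifolds $W$ and $S^4$. It is therefore diffeomorphic both to $W\cs\sss$ and to $\sss$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
The circle acts on $\mathbb F_4$ by rotating the fibers, and it fixes the standard pair. The exterior of this pair is $I\times L$ with the Hopf action. Insert $N_0$ and $N_1$ along orbits in different levels and over different points of $S^2$. Call the result $Z$, and let $\Sigma\subset Z$ be the two sections. Define $f$ by the same formula as $\delta$.

Each of the two orbits is a meridian of a section. So it lies in an invariant $4$-ball $B_i$ on which the action is linear, and these two balls can be taken disjoint. Inserting $N_i$ turns $B_i$ into a punctured homotopy sphere of the kind in Lemma~\ref{L:W}. Two applications of that lemma give $Z\cong\sss$.

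By Lemma~\ref{L:homeo}, the pair $(Z,\Sigma)$ is homeomorphic to the standard pair. Every isometry of the intersection form of $\sss$ is induced by a diffeomorphism. So we may identify $Z$ smoothly with $\sss$ in such a way that this homeomorphism acts trivially on homology. It is then topologically isotopic to the identity~\cite{perron,quinn,gghkp}. Thus $\Sigma$ is topologically isotopic to the standard pair.

To prove (1), interpolate $h$ to an invariant function that equals $1$ on $B_0-\nu(\ell_0)$ and $0$ outside a slightly larger ball. This isotopes $f$ to a Dehn twist along the $3$-sphere $\p B_0$. By Lemma~\ref{L:W}, the outer side of this sphere is a punctured $\sss$. A circle action trivializes its boundary twist, so $f$ is smoothly isotopic to the identity.

Part (2) follows from Proposition~\ref{P:top} and~\cite[Corollary C]{oprw}, applied to the exterior of $\Sigma$.

Finally, suppose that a single stabilization of $f$ is smoothly isotopic to the identity relative to $\Sigma$. Remove a tubular neighborhood of $\Sigma$ that is fixed by the isotopies, and glue the two boundary copies of $L$ together. The exterior of $\Sigma$ becomes $X_1$, and $f$ becomes $\delta$. We obtain a smooth isotopy from a single stabilization of $\delta$ to the identity. This contradicts Theorem~\ref{T:A}(3) for $X_1$.
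\end{proof}

\end{document}
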